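# Tree-Valued Heights and the Asymptotic Enumeration of Fully Packed Loops

Claude

*Autonomous unpublished manuscript*

We determine the asymptotic number of Fully Packed Loop configurations with an arbitrary link pattern, in terms of a variational problem for maps into the dual tree of the pattern. We also show that, in every size, the logarithm of the frequency of a pattern is given up to absolute constant factors by an explicit double sum.

*AMS Subject Classification: Primary 05A16; Secondary 60K35, 82B20*

## 1. Introduction

Many two-dimensional lattice models are described by a height function. Fixing the boundary heights changes the free energy by an amount proportional to the area, which is computed by minimizing the integral of a surface tension. Loop models come with another kind of boundary condition, in which one prescribes how the lines ending on the boundary are connected. We treat this non-local constraint as a Dirichlet condition for a height with values in a tree. This yields the asymptotics of the number $A_\pi$ of fully packed loop (FPL) configurations with any given link pattern $\pi$.

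Exact tiling formulae for $A_\pi$ are known when $\pi$ has three or four little arches [1–3], and $A_\pi$ is polynomial in the size of a single growing bundle of nested arches [4,5]. In [1, sect. 5.2], Di Francesco, Zinn-Justin and Zuber ask for the behavior of large patterns of a given type, and make a conjecture for equal bundles. To our knowledge, even the existence of a growth rate for a general type was open.

Let $\pi$ have $n\ge2$ arches, and let $A_n=\sum_\pi A_\pi$. Label the gaps between consecutive endpoints by $i\in\mathbb Z/2n\mathbb Z$. Write $|i-j|$ for the distance around the circle, and $d_\pi(i,j)$ for the number of arches separating the gaps $i$ and $j$.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all $n\ge 2$ and all $\pi$,*
$$c\,D(\pi)\le\log\frac{A_n}{A_\pi}\le C\,D(\pi),\qquad D(\pi)=\sum_{i\ne j}\frac{d_\pi(i,j)^2}{|i-j|^2}.\tag{1.1}$$

The second result gives the exact growth rate. The dual tree $T_\pi$ has a vertex for each face of the disk cut along $\pi$, and a unit edge for each arch. Following the boundary of the disk gives the contour $\gamma_\pi:\mathbb R/2n\mathbb Z\to T_\pi$, which runs twice over each edge. Equip the half-cylinder $\Lambda=(\mathbb R/2n\mathbb Z)\times[0,\infty)$ with the $\ell^1$ distance, and call a map *short* if it is 1-Lipschitz. Let $\sigma$ be the surface tension of the six-vertex model with weights $\frac12,\frac12,\frac{\sqrt3}2$, defined in (2.3). Set
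$$E(\pi)=\inf\Big\{\int_\Lambda\sigma(\nabla f)\ :\ f:\Lambda\to T_\pi\text{ short},\ f(\cdot,0)=\gamma_\pi\Big\}.\tag{1.2}$$

**Theorem 2.** *There is a bounded function $\varepsilon$, with $\varepsilon(r)\to0$ as $r\to\infty$, such that for all $n\ge2$ and all $\pi$,*
$$\Big|\log\frac{A_n}{A_\pi}-E(\pi)\Big|\le\varepsilon(r)\,nr,\qquad r=\max_{i,j}d_\pi(i,j).\tag{1.3}$$
*In particular, with $\kappa=\frac12\log\frac{27}{16}$,*
$$\log A_\pi=\kappa n^2-E(\pi)+o(n^2)\quad\text{uniformly in }\pi.\tag{1.4}$$

We start from the Razumov–Stroganov correspondence [6], proved by Cantini and Sportiello [7], which turns $A_\pi/A_n$ into a percolation probability. The proof of Theorem 2 follows the general scheme of variational principles for real heights [9–11]. The closest earlier work is that of Menz and Tassy [12] on uniform homomorphisms into a regular tree, from which we take the idea of gluing by a Kirszbraun extension. Here the tree encodes the connectivity and grows with $n$, and the measure is on loops rather than heights. Arguments of a similar kind occur for upper tails in first-passage percolation [13,14]. Theorem 1 may be viewed as a multiscale form of Aizenman's $e^{-ck^2}$ law for spanning clusters [15]. Finally, (1.2) is a nonlinear relative of the description of measured foliations by harmonic maps to trees [16].

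Section 2 collects the tools: maps to trees, crossing estimates and the surface tension. Section 3 proves Theorem 1. Section 4 proves Theorem 2 and applies it to some families of patterns. Open issues are discussed in section 5. The letters $c,C$ and the symbol $O$ always refer to absolute constants.

## 2. Basic ingredients: tree-valued heights and the surface tension

### 2.1. FPL and percolation

An FPL of size $n$ is a subgraph of the $n\times n$ grid with degree two at each vertex and with every second external edge occupied. Its open paths pair these $2n$ edges into a link pattern. The total $A_n$ is the number of alternating sign matrices [17], so that $\log A_n=\kappa n^2+O(\log n)$.

The integer points of $\Lambda$ are called *sites*, and are even or odd according to $x_1+x_2$. Unit squares are called *plaquettes*. A configuration $\omega$ selects one diagonal in each plaquette, independently and uniformly. The even diagonals form a critical bond percolation, and the odd ones form its dual. Connected components of either kind are called *clusters*.

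In each plaquette, draw two arcs that join midpoints of adjacent sides and avoid the diagonal. These form the lines of the $O(1)$ loop model, which are almost surely finite. The lines ending on the bottom of $\Lambda$ define a link pattern $\pi(\omega)$, whose gaps are the sites $(i,0)$. Its law is the stationary law of the Temperley–Lieb chain [8, sect. 1], so the theorem of [7] reads
$$\mathbb P(\pi(\omega)=\pi)=A_\pi/A_n.\tag{2.1}$$

### 2.2. Maps to trees

Let $T$ be a finite tree with unit edges, viewed as a metric space, whose vertices are alternately even and odd. We also allow $T=\mathbb R$, with the integers as vertices. A *height function* sends sites to vertices of the same parity, and neighbors to neighbors. A short map is *compatible* with $\omega$ if it agrees at the two ends of every diagonal of $\omega$. We need five elementary facts.

*Extension.* Let $x_i$ be points of a pseudometric space $X$, and let $p_i\in T$ satisfy $d(p_i,p_j)\le d_X(x_i,x_j)+2a$. Then there is a short map $f:X\to T$ with $d(f(x_i),p_i)\le a$. For $a=0$, one extends point by point, since pairwise intersecting balls of a tree have a common point. For $a>0$, attach a segment of length $a$ at each $x_i$ and send its tip to $p_i$.

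*Barycenters.* The barycenter of a probability measure on $T$ is the point minimizing the mean squared distance. For any coupling $(X,X')$ of two measures, their barycenters are at distance at most $\mathbb E\,d(X,X')$ [18, Thm. 6.3]. In particular, moving each point a fraction $\eta$ of the way to a root $o$ defines a $(1-\eta)$-Lipschitz map $R$. It displaces points by at most $\eta\operatorname{diam}T$.

*Rounding.* For a short map $g$, let $[g](x)$ be the vertex with the parity of $x$ that is nearest to $g(x)$. Ties occur when $g(x)$ is a vertex of the wrong parity. They are broken towards the root, with $o$ itself sent to a fixed neighbor, and downwards if $T=\mathbb R$.

Then $[g]$ is a height function. Indeed, its values at neighboring sites are at an odd distance at most 3. Distance 3 would require two ties at adjacent vertices, but then one of these vertices is rounded to the other. Rounding preserves compatibility.

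*Filling.* As $T$ has no cycle, a height function is constant on at least one diagonal of each plaquette. Suppose $\omega$ is given on some of the plaquettes of a finite region. Let $g$ be short and compatible there, possibly with values prescribed at further sites. Extending and rounding $g$, we can complete $\omega$ so that it is compatible with a height function extending $[g]$. In probability, this costs at most a factor 2 per remaining plaquette.

*Gradients.* A Lipschitz map $f$ from a planar domain to $T$ satisfies
$$d(f(x),f(x+v))=|\nabla f(x)\cdot v|+o(|v|)$$
for almost every $x$, where $\nabla f$ is the gradient of $d(o,f)$ and matters only up to sign. This is Rademacher's theorem on the preimage of each open edge. On the preimage of a vertex, both sides are $o(|v|)$ almost everywhere.

### 2.3. Link patterns as boundary conditions

Declare $\gamma_\pi(0)$ to be even, and note that $d_\pi(i,j)=d(\gamma_\pi(i),\gamma_\pi(j))$.

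**Lemma 3.** *Almost surely, $\pi(\omega)=\pi$ if and only if $\omega$ is compatible with a $T_\pi$-valued height function equal to $\gamma_\pi$ on the bottom.*

*Proof.* If $\pi(\omega)=\pi$, the $n$ boundary lines cut $\Lambda$ into faces. The map $\phi_0$ that sends a site to its face is short and compatible, and $[\phi_0]$ is the required function.

Conversely, a compatible height function labels each lattice edge by an edge of $T_\pi$, and this label is constant along each line. Every label occurs exactly twice on the bottom, which determines the pairing. ∎

For any short closed curve $\beta:\mathbb R/2n\mathbb Z\to T$, let $p(\beta)$ be the probability that $\omega$ is compatible with a height function equal to $[\beta]$ on the bottom. Thus
$$A_\pi/A_n=p(\gamma_\pi).\tag{2.2}$$

### 2.4. Crossing estimates

For a lattice square $Q$, let $3Q$ be the concentric square with three times the side. We use the Harris, BK and Russo–Seymour–Welsh (RSW) inequalities [19]. The latter provide $\ell_0$ and $c_0>0$ with the following two properties, for either parity.

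- A square $Q$ of side at least $\ell_0$ is surrounded in $3Q$ by a circuit of that parity with probability at least $c_0$.
- A $w\times L$ rectangle with $L\ge w\ge\ell_0$ is crossed lengthwise with probability at least $e^{-CL/w}$.

Let $N(Q)$ be the number of clusters of $\omega|_{3Q}$ that meet both $Q$ and $\partial(3Q)$. The following is a version of the bound in [15].

**Lemma 4.** $\mathbb P(N(Q)\ge k)\le Ce^{-ck^2}$.

*Proof.* For a square $B$ of side at least $\ell_0$, RSW and BK give $\mathbb P(N(B)\ge2j)\le2(1-c_0)^j$. For smaller squares, $N(B)$ is bounded. Hence $\mathbb E\,e^{cN(B)}\le C$ for all $B$.

Let $Q$ have side $\ell$. We may assume that $k$ is large and that $k\le C\ell$. Put $m=\lfloor bk\rfloor$, with $b$ a small constant. Consider the $O(m^2)$ cells $B$ of a grid of mesh $\lfloor\ell/m\rfloor$ such that $3B\subset3Q$. Each cluster counted by $N(Q)$ contributes to $N(B)$ for at least $cm$ cells, and distinct clusters contribute separately. So $\sum_BN(B)\ge cmN(Q)$.

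The $N(B)$ split into nine independent families. The Hölder and Markov inequalities then bound the probability by $e^{Cm^2-cmk}$, which suffices for $b$ small. ∎

### 2.5. The surface tension

For even $L$, consider integer height functions on $\mathbb Z^2$, modulo even constants, such that $h(x+Le_i)=h(x)+Ls'_i$ for some slope $s'$. Give each plaquette of the torus the weight $\sqrt3/2$ if $h$ is constant on both its diagonals, and $1/2$ otherwise. This is the six-vertex model at $\Delta=-1/2$. Let $Z_L(s,\delta)$ be the total weight of the functions with $|s'-s|_\infty\le\delta$. For $s\in[-1,1]^2$, set
$$\sigma(s)=\lim_{\delta\to0}\ \liminf_{L\to\infty}\ -L^{-2}\log Z_L(s,\delta).\tag{2.3}$$

For a lattice square $Q$ of side $L$, let $G_Q(s,\delta)$ be the event that $\omega|_Q$ is compatible with a short real function $h$ satisfying $|h(x)-s\cdot x|\le\delta L$. We write $G_L$ when $Q=[0,L]^2$.

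**Proposition 5.** *The function $\sigma$ is convex, continuous and invariant under the symmetries of the square, and*
$$c|s|^2\le\sigma(s)\le C|s|^2.\tag{2.4}$$
*Given $\eta>0$, for every sufficiently small $\delta$ and all $L\ge L_0(\eta,\delta)$,*
$$\big|L^{-2}\log\mathbb P(G_L(s,\delta))+\sigma(s)\big|\le\eta\quad\text{for all }s.\tag{2.5}$$

*Proof. From vertices to loops.* Let $q_L(s,\delta)$ be the probability that a configuration on the torus is compatible with one of the functions counted in $Z_L(s,\delta)$. Compatible height functions correspond to orientations of the loops. Following [20], weight each left or right quarter turn by $e^{\pm i\pi/12}$.

Summing over diagonals at fixed heights gives the vertex weights. Summing over orientations at fixed $\omega$ gives $2\cos(\pi/3)=1$ for each contractible loop. The other loops, at most $2L$ in number, have no net turning, and their orientations determine the slope. Hence $q_L\le Z_L\le4^Lq_L$.

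*From the torus to the square.* The increments along the boundary of a fundamental square take at most $4^L$ values. So one choice of them can be realized with probability at least $4^{-L}q_L$. Independent copies of this event fit together in a grid. For large $M$, this gives
$$\mathbb P(G_M(s,3\delta))\ge\big(4^{-L}q_L(s,\delta)\big)^{\lceil M/L\rceil^2}.\tag{2.6}$$

*From the square to the torus.* Let $L'$ be even and large, with $(1-2\eta)L'\le L\le(1-\eta)L'$. Let $h$ realize $G_L(s,\delta)$, where $\delta\le\eta^2/4$. Round $(1-\eta)s$ towards zero to a slope $s'\in(2\mathbb Z/L')^2$. On the translates of the square, put
$$g(x+L'k)=(1-\eta)h(x)+L's'\cdot k,\qquad k\in\mathbb Z^2.$$
This function is within $\delta L+4$ of the linear function of slope $s'$. Distinct translates are at least $\eta L'$ apart, so $g$ is short. The extension $\inf_y(g(y)+|x-y|)$ and its rounding have the same periods as $g$. Filling therefore gives
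$$q_{L'}(s,2\eta)\ge2^{-4\eta L'^2}\,\mathbb P(G_L(s,\delta)).\tag{2.7}$$

By (2.6) and (2.7), the limit (2.3) is unchanged if $Z_L$ is replaced by $\mathbb P(G_L)$, or $\liminf$ by $\limsup$. Clearly $\sigma(0)=0$, and filling gives $0\le\sigma\le\log2$. The inclusion
$$G_L(s',\delta)\subset G_L(s,\delta+|s-s'|_1)\tag{2.8}$$
shows that $\sigma$ is lower semicontinuous.

*Convexity.* Let $s=ts^1+(1-t)s^2$. On the unit square, take a sawtooth perturbation $u$ of $s\cdot x$ with $|u-s\cdot x|\le\eta$. We choose it to have gradients $s^1,s^2$ on parallel strips whose total areas are within $\eta$ of $t,1-t$. Cover all but an area $\eta$ by finitely many disjoint closed squares, each inside a strip.

Dilate by $L$, and impose on each square the event $G$ with its slope and tolerance $\delta$. Add constants to the resulting functions so that they approximate the dilated $u$, and multiply by $1-\eta$. The squares are at mutual distances proportional to $L$, so for small $\delta$ the result is short. Filling realizes $G_L(s,C\sqrt\eta)$ with probability at least
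$$\exp\big(-L^2(t\sigma(s^1)+(1-t)\sigma(s^2)+C\eta)\big)$$
for large $L$. Letting $\eta\to0$ proves convexity.

A finite, convex, lower semicontinuous function on a polygon is continuous [21, Thm. 10.2]. The uniform statement (2.5) now follows from (2.8) and the compactness of $[-1,1]^2$.

*Quadratic bounds.* By symmetry and convexity, $\sigma(s)\ge\sigma(|s|_\infty,0)$, and $\sigma(s)\le\sigma(|s|_1,0)$ when $|s|_1\le1$. So it suffices to treat $s=(t,0)$ with $t>0$.

For the upper bound, cut $[0,L]^2$ into vertical strips of width $w\ge\ell_0$. With probability at least $e^{-C(L/w)^2}$, they are crossed vertically by alternately even and odd paths. Put $h=j$ on the cluster of the $j$-th path, and $h=j+\frac12$ at the remaining sites between paths $j$ and $j+1$. This function is short, compatible and within $O(1)$ of $x_1/w$. Hence $\sigma(1/w,0)\le C/w^2$. Since $\sigma(t,0)$ is bounded and increasing in $t$, this suffices.

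For the lower bound, let $h$ realize $G_L((t,0),t/100)$, with $L$ a large multiple of 3. Take an integer $j$ with $|j-tL/2|\le tL/10$. Then $[h]\le j$ on the left side and $[h]>j$ on the right side. So a line separating the heights $j$ and $j+1$ runs from bottom to top. The cluster of height $j$ along it stays in $|x_1-L/2|\le L/8$, and thus meets the central square $Q$ of side $L/3$. Therefore $N(Q)\ge tL/5-1$, and Lemma 4 gives $\sigma(t,0)\ge ct^2$. ∎

We call $\int\sigma(\nabla f)$ the *energy* of $f$. Suppose that tree-valued short maps satisfy $d(f(x),f(y))\le\sum_i\lambda_id(f_i(x),f_i(y))$, with $\lambda_i\ge0$ and $\sum_i\lambda_i=1$. Then $|\nabla f\cdot v|\le\sum_i\lambda_i|\nabla f_i\cdot v|$ for all $v$. This means that $\nabla f=\sum_i\lambda_it_i\nabla f_i$ with $|t_i|\le1$. As $\sigma$ is convex and even,
$$\sigma(\nabla f)\le\sum_i\lambda_i\,\sigma(\nabla f_i)\quad\text{almost everywhere}.\tag{2.9}$$
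In particular, neither composing with a short map nor taking barycenters increases the energy.

## 3. An estimate at all scales

### 3.1. Whitney squares

For each $\ell=1,2,4,\dots$ with $\ell\le n/2$, cover the band $4\ell\le x_2\le8\ell$ by four rows of $\lceil2n/\ell\rceil$ lattice squares of side $\ell$. These *Whitney squares* $W$ are $O(n)$ in number, and they cover the region $4\le x_2\le2n$. Each $3W$ is embedded in $\Lambda$, avoids the bottom, and meets boundedly many other $3W'$.

For a short closed curve $\beta$, define the discrete Douglas integral
$$D(\beta)=\sum_{i\ne j}\frac{d(\beta(i),\beta(j))^2}{|i-j|^2}.$$
Then $D(\gamma_\pi)=D(\pi)$. The terms with $|i-j|=1$ show that $D(\pi)\ge4n$.

### 3.2. Constructing configurations

**Proposition 6.** *Let $\beta$ be a short closed curve in a finite tree.*

*(i) It has a short extension to $\Lambda$ of energy at most $C(D(\beta)+n)$.*

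*(ii) We have $p(\beta)\ge e^{-C(D(\beta)+n)}$.*

*Proof of (i).* Let $U$ be a random variable with density $(1-|u|)_+$. For $x_2\le2n$, let $f(x)$ be the barycenter of the law of $\beta(x_1+x_2U)$. Coupling through $U$ shows that $f$ is short. At $x_2=2n$ the argument of $\beta$ is uniform modulo $2n$, so $f$ is constant there. We keep this constant above.

Let $W$ have side $\ell$, and let $I_W$ be the interval of length $21\ell$ centered below it. For $x\in3W$, the density of $x_1+x_2U$ is supported in $I_W$ and is $C\ell^{-2}$-Lipschitz as a function of $x$.

Two measures $\mu,\nu$ on the tree can be coupled at a mean distance at most $\int d(\cdot,z)\,d|\mu-\nu|$, for any point $z$. Averaging over $z=\beta(t')$ with $t'\in I_W$ shows that $f$ is $(k_W/\ell)$-Lipschitz on $3W$, where
$$k_W=C\ell^{-2}\iint_{I_W^2}d(\beta(t),\beta(t'))\,dt\,dt'.$$
A pair $(t,t')$ occurs boundedly often for each size $\ell$, and only if $\ell\ge c|t-t'|$. By Cauchy–Schwarz,
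$$\sum_Wk_W^2\le C\iint\frac{d(\beta(t),\beta(t'))^2}{|t-t'|^2}\,dt\,dt'\le C(D(\beta)+n).\tag{3.1}$$
Together with (2.4), this proves (i).

*Proof of (ii).* Let $\phi=[f]$. Call a plaquette *sensitive* if $\phi$ differs at the two ends of one of its diagonals, which we call *bad*. Those two values are at distance 2, and their midpoint $v$ is the value of $\phi$ on the other diagonal. We call $v$ the *label* of the plaquette. By continuity, $f$ takes the value $v$ somewhere on the bad diagonal. No plaquette above height $2n$ is sensitive.

For each $W$, put $b=\lfloor\ell/(20(1+k_W))\rfloor$. If $b<\ell_0$, then $W$ has $O(1+k_W^2)$ plaquettes. Otherwise, cover $W$ by $O(1+k_W^2)$ lattice cells $B\subset W$ of side $b$. The oscillation of $f$ on each $3B$ is less than $1/2$. We impose two kinds of conditions.

1. A sensitive plaquette below height 4, or in a square $W$ with $b<\ell_0$, does not carry its bad diagonal.
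2. A cell $B$ containing a sensitive plaquette with label $v$ is surrounded in $3B$ by a circuit with the parity of $v$.

In case 2 we have $d(f,v)<1/2$ on $3B$, so $\phi=v$ along the circuit.

Each condition has probability at least $c$, and is increasing in the diagonals with the parity of its label. Conditions with different labels involve disjoint sets of plaquettes. Indeed, a sensitive plaquette has a single label $v$ and contains a point where $f=v$, while condition 2 involves only plaquettes on which $d(f,v)<1/2$.

The even and odd families of conditions are thus independent, and the Harris inequality applies within each. By (3.1), all the conditions hold with probability at least $e^{-C(D(\beta)+n)}$.

Assume that they hold. Let $d_\omega(x,y)$ be the least number of lattice edges in a path from $x$ to $y$ made of lattice edges and diagonals of $\omega$. Consider such a path between two bottom sites. If it uses a bad diagonal, that diagonal lies in a cell satisfying condition 2. The path then meets the corresponding circuit both before and after the diagonal, and we replace the part in between by an arc of the circuit. This removes a bad diagonal, and adds neither bad diagonals nor lattice edges.

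After finitely many such steps, $\phi$ changes along the path only on lattice edges. Hence $[\beta]$ is short for $d_\omega$ on the bottom. Extend it to a $d_\omega$-short map on all sites. Such a map is short and compatible with $\omega$, and its rounding is the required height function. ∎

By (2.2), part (ii) gives the upper bound in (1.1).

### 3.3. The converse bound

Suppose that $\pi(\omega)=\pi$, and let $\phi_0$ be the face map of Lemma 3. Each boundary line is bordered on either side by a cluster that reaches the bottom. If two sites of $W$ are separated by $k$ boundary lines, then $W$ meets such clusters in at least $k$ different faces. Therefore
$$\operatorname{diam}\phi_0(W)\le N(W).$$

Let $e_\ell(i)$ be the sum of $N(W)$ over the boundedly many Whitney squares of side $\ell$ within horizontal distance $4\ell$ of $i$. For $i\ne j$, let $\ell$ be the least Whitney size with $4\ell\ge|i-j|$. Going from $(i,0)$ up to height $4\ell$, across, and down to $(j,0)$ gives
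$$d_\pi(i,j)\le8+\sum_{\ell'\le\ell}\big(e_{\ell'}(i)+e_{\ell'}(j)\big).$$
For given $i$ and $\ell$ there are $O(\ell)$ such $j$, all with $|i-j|\ge\ell$. Moreover, Cauchy–Schwarz gives
$$\Big(\sum_{\ell'\le\ell}e_{\ell'}\Big)^2\le C\sum_{\ell'\le\ell}(\ell/\ell')^{1/2}e_{\ell'}^2.$$
Summing over the dyadic sizes $\ell$, we obtain
$$D(\pi)\le Cn+C\sum_{\ell'}\frac1{\ell'}\sum_ie_{\ell'}(i)^2\le Cn+C\sum_WN(W)^2.\tag{3.2}$$

The variables $N(W)$ split into boundedly many independent families. Lemma 4 and Hölder's inequality give $\mathbb E\exp(c\sum_WN(W)^2)\le e^{Cn}$. Hence
$$A_\pi/A_n\le e^{-cD(\pi)+Cn}.\tag{3.3}$$

It remains to remove the term $Cn$. Two adjacent gaps cannot both lie under little arches. So there are at least $n/2$ gaps of equal parity that do not. At each of them, independently, the two adjacent plaquettes would create a little arch with probability $1/4$. Thus $A_\pi/A_n\le(3/4)^{n/2}$. A suitable weighted geometric mean of this bound and (3.3) completes the proof of Theorem 1. ∎

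## 4. The variational formula and its applications

We write $\Lambda_Y$ for the part of $\Lambda$ below height $Y$. Since $d_\pi(i,j)\le\min(r,|i-j|)$, we have $D(\pi)\le Cnr$. By Proposition 6,
$$0\le E(\pi)\le Cnr,\qquad0\le\log(A_n/A_\pi)\le Cnr.\tag{4.1}$$
So we only have to prove (1.3) for large $r$.

### 4.1. Almost affine squares

Say that $f$ is *$\delta$-affine with slope $s\in[-1,1]^2$* on a square $Q$ of side $L$ if
$$\big|d(f(x),f(y))-|s\cdot(x-y)|\big|\le\delta L\qquad(x,y\in Q).$$
This has two consequences.

(a) Let $x_0$ be a corner minimizing $s\cdot x$. Then $h(x)=d(f(x),f(x_0))+s\cdot x_0$ is a short function of $f(x)$, and $|h-s\cdot x|\le\delta L$.

(b) By extension, there is a short map $\theta:\mathbb R\to T$ with $d(\theta(s\cdot x),f(x))\le\delta L$ on $Q$.

The next lemma is a soft form of quantitative metric differentiation [22].

**Lemma 7.** *For every $\delta>0$ there is $m_0$ with the following property. For any short map from a square to a tree, there is $m\le m_0$ such that the map is $\delta$-affine on all but a fraction $\delta$ of the cells of the $m\times m$ subdivision.*

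*Proof.* Rescale to the unit square, and suppose that $f_k$ fails for all $m\le k$. A subsequence of the pseudometrics $d(f_k(x),f_k(y))$ converges uniformly to a pseudometric $d_\infty\le|x-y|$. This limit satisfies the four-point condition of tree metrics.

By Kirchheim's theorem [23, Thm. 2], for almost every $x$ there is a seminorm such that
$$d_\infty(y,z)=\|y-z\|_x+o(|y-x|+|z-x|).$$
The seminorm inherits the four-point condition. It cannot be a norm, because a geodesic space satisfying that condition is a real tree and contains no circle. So $\|v\|_x=|s\cdot v|$ for some $s\in[-1,1]^2$.

By dominated convergence, for some $m$ the limit is $\delta/2$-affine on all but a fraction $\delta$ of the cells. This $m$ then works for $f_k$ when $k$ is large, a contradiction. ∎

### 4.2. Sewing and capping

Fix a large integer $K$, and then a small $\eta>0$. Choose $\delta\le\eta^2/2$ such that (2.5) applies, and such that $|\sigma(s)-\sigma(s')|\le\eta$ whenever $|s-s'|_\infty\le2\delta$. Let $m_0$ be given by Lemma 7 for $\delta/2$. We take $r$ large in terms of these parameters.

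Let $f:\Lambda_Y\to T_\pi$ be short, with $Y\le Kr$ and bottom values $\gamma_\pi$. Choose a multiple $\ell$ of $m_0!$ between $\eta r/2$ and $\eta r$. Pack $\Lambda_Y$ with squares of side $\ell$, starting at the origin, and apply Lemma 7 to each of them. Keep the good cells, and move their slopes into a fixed finite $\delta/2$-net for the $\ell^1$ norm.

The resulting family $(Q,s_Q)$ is called an *atlas* of $f$. Its lattice squares $Q$ have disjoint interiors and sides $L_Q\in[\ell/m_0,\ell]$. The map $f$ is $\delta$-affine on $Q$ with slope $s_Q$. Since $r\le n$, the uncovered area is $O(\eta Knr)$. For given $Y$, at most $e^{C'n}$ atlases can arise, where $C'$ depends only on the parameters. We set
$$S=\sum_Q|Q|\,\sigma(s_Q).$$

Let $Q^-$ be $Q$ with a margin $\lceil\eta L_Q\rceil$ removed, and let $\theta_Q$ be given by (b). Put $w=\lceil2\eta r\rceil$, and let $Y'$ be the least even integer with $Y'\ge Y+2w$. Recall the contraction $R$ of section 2.2.

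**Lemma 8 (sewing).** *Let $h_Q$ be short real functions on the $Q^-$, or on their sites, with $|h_Q-s_Q\cdot x|\le\delta L_Q$. The following prescription defines a short map on a subset of $\Lambda_{Y'}$:*

- *$\gamma_\pi$ on the bottom;*
- *$R\circ\theta_Q\circ h_Q$ on $Q^-$, translated upwards by $w$;*
- *$f(\cdot,Y)$ at height $Y'$.*

*The area of $\Lambda_{Y'}$ outside the translated squares is $O(\eta Knr)$.*

*Proof.* The map is short on each piece. Each point $x$ of a piece comes from a point $\bar x\in\Lambda_Y$ by a vertical translation. Its value differs from $Rf(\bar x)$ by at most $\eta r$ on the two circles, and by at most $2\delta L_Q\le\eta^2L_Q$ on the squares. The map $Rf$ is $(1-\eta)$-Lipschitz.

For points of two different squares, $|x-y|=|\bar x-\bar y|\ge\eta(L_Q+L_{Q'})$. The slack $\eta|x-y|$ then absorbs both errors. For a point of a circle and a point of another piece, $|x-y|\ge|\bar x-\bar y|+w$, and $w$ absorbs both errors. The area bound is immediate. ∎

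**Lemma 9 (capping).** *Let $f:\Lambda_{Kr}\to T_\pi$ be short, with energy $O(nr)$. Then for some $Y\le Kr$, the curve $\beta=f(\cdot,Y)$ satisfies $D(\beta)=O(nr/\sqrt K)$.*

*Proof.* By (2.4) and Fubini's theorem, we may choose $Y$ with $\int|\beta'|^2\le Cn/K$. Then, for $1\le k\le n$,
$$\sum_id(\beta(i),\beta(i+k))^2\le\min\big(Cnk^2/K,\ 2nr^2\big).$$
Divide by $k^2$ and sum over $k$, splitting the sum at $k=r\sqrt K$. ∎

### 4.3. Proof of Theorem 2

Put $\mathcal R=(\eta K+K^{-1/2})nr+n$.

*Lower bound on $A_\pi$.* Take $f$ as in (1.2), with energy at most $E(\pi)+1$. By (4.1), Lemma 9 provides $Y$ and $\beta$. Take an atlas of $f$ on $\Lambda_Y$.

On each $Q$, the function $h$ of (a) has a mean gradient within $2\delta$ of $s_Q$ in each coordinate. By (2.9) and Jensen's inequality,
$$\int_Q\sigma(\nabla f)\ge\int_Q\sigma(\nabla h)\ge|Q|\,(\sigma(s_Q)-\eta).$$
Hence $S\le E(\pi)+O(\mathcal R)$.

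Impose the event $G(s_Q,\delta)$ on each translated square $Q^-$. By (2.5) and independence, this has probability at least $e^{-S-O(\mathcal R)}$. Sew the resulting functions by Lemma 8, and fill the rest of $\Lambda_{Y'}$, at a further cost $e^{-O(\mathcal R)}$. The configuration on $\Lambda_{Y'}$ is then compatible with a height function equal to $\gamma_\pi$ on the bottom and to $[\beta]$ on the top.

Independently, this function extends compatibly above height $Y'$ with probability $p(\beta)$. By Proposition 6(ii) and Lemma 9, $p(\beta)\ge e^{-O(\mathcal R)}$. Lemma 3 now gives
$$\log(A_n/A_\pi)\le E(\pi)+O(\mathcal R).\tag{4.2}$$

*Upper bound on $A_\pi$.* Suppose that $\pi(\omega)=\pi$. Extend the height function of Lemma 3 to a short map $f$ on $\Lambda_{Kr}$. Its bottom values are $\gamma_\pi$. Take an atlas of $f$.

Since $f$ is compatible with $\omega$, (a) shows that $\omega\in\bigcap_QG_Q(s_Q,\delta)$. For a fixed atlas, this intersection has probability at most $e^{-S+O(\mathcal R)}$, by (2.5) and independence.

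We claim that every atlas arising in this way satisfies
$$S\ge E(\pi)-O(\mathcal R).\tag{4.3}$$
To see this, apply Lemma 8 with $h_Q=s_Q\cdot x$, and extend the result to a short map $\tilde f$ on $\Lambda_{Y'}$. By (2.9) and $\sigma\le\log2$, its energy is at most $S+O(\mathcal R)$.

If this energy is at least $E(\pi)$, then (4.3) holds. Otherwise it is $O(nr)$, and Lemma 9 applies to $\tilde f$. Cut $\tilde f$ at the height so obtained, and continue it upwards by Proposition 6(i). This gives a competitor in (1.2) with energy at most $S+O(\mathcal R)$, so (4.3) holds again.

Summing over the atlases, we find
$$\log(A_n/A_\pi)\ge E(\pi)-O(\mathcal R)-C'n.\tag{4.4}$$

Divide (4.2) and (4.4) by $nr$. Let $r\to\infty$, then $\eta\to0$, and then $K\to\infty$. With (4.1), this proves (1.3). Finally, (1.4) follows because $r\le n$. ∎

### 4.4. Patterns of a given type

Let $N\pi$ be obtained from $\pi$ by replacing each arch with $N$ parallel arches. Its tree and contour are those of $\pi$, dilated by $N$. So $E(N\pi)=N^2E(\pi)$, and
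$$\lim_{N\to\infty}N^{-2}\log A_{N\pi}=\kappa n^2-E(\pi).\tag{4.5}$$
This is the growth rate asked for in [1], for any number and arrangement of bundles in fixed proportions.

### 4.5. Repeated motifs

Let $\rho$ be any pattern of $m$ arches drawn on a line, and let $\rho^p$ consist of $p$ copies of $\rho$ side by side.

**Corollary 10.** *For $p\ge2$ we have $E(\rho^p)=\frac p2E(\rho^2)$. Consequently, as $m\to\infty$, uniformly in $\rho$ and $p\ge2$,*
$$\log A_{\rho^p}=\kappa m^2p(p-2)+\frac p2\log A_{\rho^2}+o(pm^2).\tag{4.6}$$

*Proof.* The tree of $\rho^p$ consists of $p$ copies of $T_\rho$, glued at the outer face $o$. The contour intertwines the translation by $2m$ with the cyclic permutation of the copies. Replace a competitor $f$ by the barycenter of its $p$ conjugates under this symmetry. It becomes equivariant, and by (2.9) its energy does not increase.

Lift $f$ to the upper half-plane. Each component of $\{f\ne o\}$ is mapped into a single branch at $o$. On the components that miss the boundary, reset $f=o$. This keeps $f$ short and equivariant, and does not increase the energy.

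Each remaining component meets only one excursion of the contour away from $o$. Indeed, two excursions into the same branch differ by a multiple of $2mp$. A component meeting both would contain a path from a boundary point $a$ to $a+2mpk$, with $k\ge1$. As $pk\ge2$, the endpoints of this path interlace with those of its translate by $2m$, so the two paths intersect. This is impossible, since they are mapped into different copies of $T_\rho\setminus\{o\}$.

We may therefore lift $f$ to the tree made of copies of $T_\rho$ indexed by $\mathbb Z$, sending each component into the copy to which its excursion belongs. The lift is equivariant. It is also short, because any path between two components meets $\{f=o\}$. Reducing the indices modulo $p'$ gives a competitor for $\rho^{p'}$ with the same energy per motif. Hence $E(\rho^{p'})/p'\le E(\rho^p)/p$ for all $p,p'\ge2$, and equality follows by symmetry.

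Now apply (1.3) to $\rho^p$ and to $\rho^2$, for both of which $r\le2m$. ∎

As a check, take for $\rho$ a single bundle, so that $A_{\rho^2}=1$. Then (4.6) gives $\kappa m^2((p-1)^2-1)$, the leading term conjectured in [1].

If $\rho$ consists of two bundles $a,b$ lying under $e$ arches, then $\rho^2$ is the pattern $(a,b|2e|a,b)$ counted by a determinant in [1]. That single determinant thus governs the growth of all the patterns $\rho^p$, which have arbitrarily many little arches.

## 5. Conclusion

We have expressed the exponential growth rate of the number of FPL with any link pattern as the minimal energy of a map into the dual tree. We have also found the order of magnitude of $\log(A_n/A_\pi)$ in every regime. Several questions remain.

### 5.1. Solving the variational problem

For three bundles, (4.5) and the bijection of [2] show that $E(\pi)$ is given by the asymptotics of the MacMahon formula, although $\sigma$ is not a free-fermion surface tension. We do not have a closed form for a general tree.

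The Bethe Ansatz predicts $\sigma$ itself [24]. For square ice, Bufetov and Obukhov have recently combined it with a variational principle to find the limit shape of alternating sign matrices [25]. It would be interesting to treat (1.2) in the same way.

### 5.2. Finer asymptotics

The remainder $O(\log n)$ conjectured in [1] for equal bundles is beyond our method. Moreover, (1.3) gives an asymptotic equivalent of $\log(A_n/A_\pi)$ only when $r\to\infty$ and $D(\pi)$ is of order $nr$. In the other regimes we have only (1.1). We expect that $\log(A_n/A_\pi)\sim E(\pi)$ whenever $D(\pi)/(n\log n)\to\infty$, but we have not proved this.

The scale $n\log n$ is a natural one. For a uniformly chosen link pattern, $d_\pi(i,i+k)$ is distributed as the height of a uniform Dyck path at step $k$, whose mean square is of order $k$ for $k\le n$. By Theorem 1, the geometric mean of all the numbers $A_\pi$ of size $n$ is therefore $A_n\,e^{-\Theta(n\log n)}$. The constant in this exponent is unknown.
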